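# Exact Quantization Conditions for the Quantum Gelfand–Dickey Hierarchies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint spectrum of all local Hamiltonians of the quantum Gelfand–Dickey ($\mathfrak{sl}_r$ KdV) hierarchy, for every $r\ge3$ and at every level, when the central charge and highest weight are generic. First, we show that the stationary states correspond bijectively to the solutions of Litvinov's Bethe equations without twist. Next, we identify these solutions with the affine opers whose monodromy is trivial away from $0$ and $\infty$. Finally, we show that the eigenvalue of each Hamiltonian is a WKB period of the oper. This proves the Feigin–Frenkel conjecture for the local Hamiltonians of these hierarchies, with apparent singularities allowed to coalesce.

## 1 Introduction and statement of result

Moll [Mo] showed that the spectrum of the quantum periodic Benjamin–Ono equation is obtained without error by imposing discrete conditions on classical spectral data. One would like such a description for other quantized soliton equations. The basic test is the family of Gelfand–Dickey hierarchies, whose quantizations form the integrable structure of conformal field theories with $\mathcal W$-symmetry. Feigin–Frenkel [FF2] conjectured that their spectra are described by ordinary differential operators without monodromy. In this paper we prove such a description in every rank $r\ge3$. The result is Theorem 1.5.

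### 1.1 Quantum Gelfand–Dickey hierarchy

Fix a coefficient of quantization $g$ and a weight $p\in\mathbb C^r$, and put
$$\varepsilon=1-g,\qquad h=\varepsilon/2,\qquad d(\xi)=\prod_{l=1}^r(\xi-p_l),\qquad \pi_j=\sum_l p_l^j .$$
Unless stated otherwise, $g$ is transcendental. We call $(g,p)$ *generic* if $g,p_1,\dots,p_r$ are algebraically independent over $\mathbb Q$.

Let $\mathcal F$ be the Fock space of the currents
$$J_l(u)=\sum_{m\in\mathbb Z}a^l_me^{imu},\qquad [a^l_m,a^{l'}_n]=gm\,\delta_{ll'}\delta_{m+n,0},\qquad a^l_0=p_l .$$
Let $\alpha_m$ be the modes of $J=\sum J_l$, and put $\bar J_l=J_l-J/r$. The common kernel $V=\bigoplus V_N$ of the $\alpha_m$, $m>0$, is the Fock space of the $\bar J_l$. Generically it is the Verma module of $\mathcal W(\mathfrak{sl}_r)$ with $c=(r-1)(1-r(r+1)\varepsilon^2/g)$. The dimension of $V_N$ is the number of $(r-1)$-tuples of partitions of total size $N$.

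Give weight $1$ to $J_l$ and to $\mathsf D=-i\partial_u$. For a differential polynomial $A$, let $\oint A$ be the average of $A(u)$ over the circle. Products of fields are defined by subtracting the contraction $-g(u-u')^{-2}$. The cubic Hamiltonian is
$$I_2=\oint\Big(\tfrac13\sum_l\bar J_l^3+\varepsilon\sum_{l>l'}\bar J_l\,\mathsf D\bar J_{l'}\Big).\tag{1.1}$$
For $l\in\mathbb Z/r$, let $e^{\varphi_l}$ be the vertex operator that raises $p_l$ by $g$ and lowers $p_{l+1}$ by $g$. The $\mathsf S_l=\oint e^{\varphi_l}$ are the screening operators.

**Proposition 1.1.** *For $r\ge3$ and $k\ge1$ there is a unique operator $I_k=\oint A_k(\bar J)$ commuting with $I_2$, such that $A_k$ has weight $k+1$ and derivative-free part*
$$\rho_k=-\frac rk\,[\xi^{-1}]\prod_l(\xi-\bar J_l)^{k/r}.$$
*It commutes with all $r$ screening operators, and it vanishes exactly when $r\mid k$.*

Thus the $I_k$ are the local integrals of motion of Feigin–Frenkel [FF1]. We construct them in Sections 5 and 6, because we need to control their dependence on $r$.

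### 1.2 Opers and their periods

Write $z=e^t$, $\partial=d/dt$ and $Q=z+\lambda z^g$.

**Definition 1.2.** An *oper* of weight $p$ and level $N$ is an operator
$$L=\partial^r-\pi_1\partial^{r-1}+u_2(z)\partial^{r-2}+\dots+u_r(z)$$
with rational coefficients, finite at $z=0$ and $z=\infty$, such that:

- $L|_{z=0}=d(\partial)$ and $u_2(0)-u_2(\infty)=gN$;
- for every $\lambda\in\mathbb C$, all solutions of $L\psi=Q\psi$ are meromorphic in $t$.

Suppose that every pole has exponents $-1,1,\dots,r-2,r$. Then $L$ is the scalar form of an oper of [FF2, FH, MRa], and $N$ is its number of poles (see Section 8.2).

Put $\theta=z/Q$, so that $\partial Q=(g+\varepsilon\theta)Q$ and $\partial\theta=\varepsilon\theta(1-\theta)$. The equation $L\psi=Q\psi$ has a unique formal WKB solution
$$\partial\log\psi=Q^{1/r}+\sum_{k\ge0}Q^{-k/r}\sigma_k(\theta),\qquad\sigma_k\in\mathbb C[\theta^{\pm1}],\tag{1.2}$$
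where the $u_i$ are expanded in powers of $z^{-1}=(\theta Q)^{-1}$.

**Definition 1.3.** For $k\geq1$, the $k$th *period* of $L$ is $\Pi_k(L)=r\langle\sigma_k\rangle$, where
$$\langle\theta^m\rangle=\frac{(-kg/r\varepsilon)_m}{(k/r)_m},\qquad(a)_m=\frac{\Gamma(a+m)}{\Gamma(a)} .$$

The functional $Q^{-k/r}\sigma\mapsto\langle\sigma\rangle$ kills $t$-derivatives. It is integration over a Pochhammer contour, normalized by $\langle1\rangle=1$.

The same definition applies to a pseudodifferential operator $Y(\partial)$ with $Y(\xi)=\xi^r\exp(-\sum_{j\ge1}\pi_j(Y)\xi^{-j}/j)$. Then $\Pi_k(Y)$ is a polynomial in the $\pi_j(Y)$. Its coefficients are rational in $g$ and $r$, and regular at positive integers $r$. By Lagrange inversion, its part of weight $k+1$ is $-\frac rk[\xi^{-1}]Y^{k/r}$. In particular
$$\Pi_k(Y)=\frac{\pi_{k+1}(Y)}{k+1}+\big(\text{a polynomial in }\pi_1(Y),\dots,\pi_k(Y)\big).\tag{1.3}$$

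### 1.3 Bethe equations

**Definition 1.4.** An *admissible solution* of level $N$ is a set $x=\{x_1,\dots,x_N\}$ with $x_{ij}:=x_i-x_j\notin\{0,\pm1,\pm g,\pm\varepsilon\}$ for $i\neq j$, with $d(x_i\pm h)\neq0$, and with
$$\frac{d(x_i-h)}{d(x_i+h)}=\prod_{j\ne i}\frac{(x_{ij}+1)(x_{ij}-g)(x_{ij}-\varepsilon)}{(x_{ij}-1)(x_{ij}+g)(x_{ij}+\varepsilon)},\qquad i=1,\dots,N.\tag{1.4}$$

To any polynomial $\tau(\xi)=\prod_j(\xi-x_j)$ we attach
$$Y_x(\xi)=d(\xi)\,\frac{\tau\big(\xi+\frac{1+g}2\big)\,\tau\big(\xi-\frac{1+g}2\big)}{\tau(\xi+h)\,\tau(\xi-h)} .\tag{1.5}$$
Equations (1.4) say that $Y_x$ has opposite residues at $x_i+h$ and $x_i-h$. The expansion of $\log (Y_x/d)$ at infinity determines all power sums of $x$. By (1.3), the numbers $\Pi_k(Y_x)$ therefore determine $x$.

### 1.4 Statement of result: exact quantization conditions

**Theorem 1.5.** *Let $r\ge3$ and $N\ge0$, and let $(g,p)$ be generic.*

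- [Part I: Bethe equations] *There are exactly $\dim V_N$ admissible solutions of level $N$. They label a basis $v_x$ of $V_N$ such that*
$$I_kv_x=\Pi_k(Y_x)\,v_x\qquad\text{for all }k\ge1 .$$
*The joint spectrum is simple.*
- [Part II: Opers] *There is an explicit bijection $x\mapsto L_x$ from admissible solutions of level $N$ to opers of weight $p$ and level $N$, and $\Pi_k(L_x)=\Pi_k(Y_x)$. Hence there are exactly $\dim V_N$ such opers, and their periods are the joint eigenvalues of the $I_k$ on $V_N$.*

For example, when $\pi_1=0$ the first two eigenvalues are $\frac12\pi_2+gN-\frac{g(r-1)}{24}$ and $\frac13\pi_3+2g\sum x_j$.

### 1.5 Interpretation of result: profiles and quantum numbers

In the notation of [Mo], our units are $\varepsilon_1=1$, $\varepsilon_2=-g$ and $\hbar=g$. Take $r=1$, and let the $x_j$ be the abscissas of the centres of the rectangles in an anisotropic partition. Then the zeros and poles of (1.5) are the minima and maxima of the profile, and $1/Y_x$ is the Nazarov–Sklyanin eigenvalue [NS]. Theorem 1.5 says that the same function carries the Gelfand–Dickey spectrum once the lattice conditions on $x$ are replaced by (1.4).

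The lattice reappears as $g\to0$. The roots then form strings of length $\ell$ centred at the solutions $c$ of $d(c+\ell/2)=d(c-\ell/2)$. These are the closed gaps of the constant classical Lax operator. The number of strings at each gap plays the role of its Bohr–Sommerfeld quantum number.

### 1.6 Outline

Section 2 discusses earlier work. Section 3 proves two rigidity lemmas for local operators. Section 4 constructs an intertwiner acting on Jack polynomials. Its trace gives the vacuum eigenvalues in Section 5, and one of its matrix elements gives the stationary states in Section 7. Section 6 lets us pass from large rank to every rank. Section 8 relates opers and Bethe roots. Section 9 proves Theorem 1.5.

## 2 Comments and comparison with previous results

### 2.1 Comparison with results on opers

The correspondence was discovered for $r=2$ by Dorey–Tateo [DT], and extended conjecturally to excited states by Bazhanov–Lukyanov–Zamolodchikov [BLZ2]. In higher rank, the ground state operator was proposed in [DDT, BHK] and the excited state operators in [FF2, FH]. Masoero–Raimondo [MRa] made the conditions on the apparent singularities explicit.

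Periods and eigenvalues have been compared by calculation at low spin and level, for instance in [APSST, KP]. For $r=2$, Conti–Masoero [CM] studied the counting problem at large weight, and Masoero–Ruzza [MRu] treated the free-fermion point $c=-2$. For $r\ge3$ we know of no earlier proof of the eigenvalue formula for all spins, even at $N=0$.

### 2.2 Comparison with results on Bethe equations

Equations (1.4), with an additional twist parameter, were proposed for the quantum intermediate long wave hierarchy by Nekrasov–Okounkov and by Litvinov [Li]. For generic twist they were derived in [FJMM, FJM, AO, LV]. The Benjamin–Ono equation has twist $0$. Our case is twist $1$, where the intermediate long wave Hamiltonian has a pole. Procházka–Watanabe [PW] and Kudrna–Procházka [KP] asked for a map between these Bethe roots and opers. Part II supplies one.

### 2.3 Comments on the method and scope

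Several ingredients have known precedents.

- The intertwiner is a Calogero–Sutherland kernel identity, in the spirit of [AMOS, GR].
- Evaluation at Bethe roots as a trace on a shuffle bimodule is due to [FJMM].
- Coulomb gases were expanded in Jack polynomials in [FLS]. Their poles in the coupling are discussed for $r=2$ in [BLZ1].
- Section 8 adapts the Baker–Akhiezer method of [DK, Kr] and the local conditions of [DG, Wi].

The main new steps are the extraction of $I_k$ and its vacuum eigenvalue from a single residue, the interpolation in rank, and the smoothing argument that counts all opers.

We do not treat $r=2$ or the nonlocal Hamiltonians. Our count includes apparent singularities of every type. We do not prove that generically they all have the simplest exponents.

## 3 Quantum Hamiltonians: dispersionless symbols

In this section we show that an operator commuting with $I_2$ is determined by its derivative-free part. We also show that in large rank it commutes with the screening operators.

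### 3.1 Uniqueness

The *degree* of a monomial is its number of factors $J_l$. The *symbol* of $A$ is its part of top degree. If $A$ has positive weight and $\oint A=0$ for a Zariski dense set of $p$, then its symbol integrates to zero on trigonometric polynomials. By induction on degree, $A$ is then a total derivative.

Put $\delta=-g^{-1}\operatorname{ad}I_2$. By Wick's theorem, $\delta$ raises degree by at most one. Writing $v_l$ for the symbol of $\bar J_l$, it acts on symbols as the derivation
$$\delta v_l=(v_l^2-\mathsf m_2)',\qquad \mathsf m_j=\tfrac1r\textstyle\sum_l v_l^j,\qquad\sum_l v_l=0.\tag{3.1}$$
The characteristic speeds of (3.1) are $2c_i$, where $c_1,\dots,c_{r-1}$ are the critical points of $\prod(\xi-v_l)$. The eigenvectors are $((c_i-v_l)^{-1})_l$. The derivative of $c_i$ along its eigenvector is $\sum(c_i-v_l)^{-3}/\sum(c_i-v_l)^{-2}$. It vanishes only if the third derivative of the polynomial vanishes at $c_i$, which for $r\geq3$ is not the generic case.

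**Lemma 3.1.** *Let $r\ge3$. A polynomial local functional conserved by (3.1), with exactly $m\ge1$ derivatives in each monomial, is zero. Hence, for any $g\neq0$, an operator $\oint A(\bar J)$ of fixed weight that commutes with $I_2$ is determined by the derivative-free part of $A$.*

*Proof.* Suppose the functional is nonzero, and expand it around a generic real constant state. Its lowest nonzero term is conserved by the linearized flow. In characteristic coordinates, the coefficient of a product of Fourier modes $w_{i_1}(n_1)\cdots w_{i_s}(n_s)$ is a polynomial on the hyperplane $\sum n_a=0$. It is annihilated by $\sum c_{i_a}n_a$, so it vanishes unless all $i_a$ agree.

The functional is therefore nonzero on the simple waves of some family $i$. These are parametrized by $w=2c_i$ and obey $\delta w=ww'$. The variational derivative $\mathcal E$ of a conserved functional satisfies $\delta\mathcal E=w\mathcal E'$, so it is constant along characteristics. If $w'\ne0$, then along a characteristic, in one direction of time, $w$ is constant and all its spatial derivatives tend to $0$. Thus $\mathcal E=0$ (compare [LZ]), a contradiction.

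For the last claim, apply this to the symbol of a density of minimal degree. ∎

### 3.2 Screening operators

Fix $l$, and put $w=J_l-J_{l+1}$, $2c=\bar J_l+\bar J_{l+1}$ and $\varphi=\varphi_l$. Wick's theorem gives
$$\mathsf De^\varphi=-we^\varphi,\qquad\delta e^\varphi=\mathsf D(2c\,e^\varphi).\tag{3.2}$$
For $l<r$, the cubic terms of (1.1) contribute $(-2cw+2g\mathsf Dc)e^\varphi$ and the quadratic terms contribute $2\varepsilon(\mathsf Dc)e^\varphi$. The case $l=r$ follows, since $\sum\bar J_l=0$ makes (1.1) invariant under cyclic permutations.

**Lemma 3.2.** *Let $A(\bar J)$ have weight $k+1$, with $1\le k<r-2$. If $\oint A$ commutes with $I_2$, then it commutes with $\mathsf S_l$.*

*Proof.* The commutator $[\oint A,e^\varphi]$ is a normally ordered product $Be^\varphi$, with $B$ of weight $k$. Suppose it is not a total derivative. Modulo total derivatives choose $B$ of minimal degree, so that its symbol $B_0$ is not divisible by $w$. By the Jacobi identity, $\delta(Be^\varphi)$ is a total derivative. So (3.2) gives
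$$XB_0\equiv0\pmod w,\qquad X=\delta-2c\,\mathsf D .$$

Modulo $w$, the variables are $w',w'',\dots$ and the jets of the $v_m$ with $m\ne l,l+1$. Here $2c=-\sum v_m$. Keep only the terms of lowest degree in the jets of $w$. On these, (3.1) gives
$$Xw^{(j)}=2(j+1)c'w^{(j)}+(\text{lower derivatives of }w),\qquad X(c-v_m)=2(c-v_m)v_m' .$$
Let $b\neq0$ be the coefficient of the lexicographically highest monomial in the $w^{(j)}$. Then $Xb=-\mu c'b$, where $\mu$ is the sum of $2(j+1)$ over the factors of that monomial.

Since $X\log\prod(c-v_m)=-4c'$, the function $b\prod(c-v_m)^{-\mu/4}$ is killed by $X$. The linear map $(v_m')\mapsto(Xv_m)$ is generically invertible, so inspection of the highest jets shows that this function is constant. But $\deg b\le k<r-2$, and either $\mu=0$ or $\mu\ge4$. So $\mu=0$ and $b$ is constant, contradicting $k\ge1$. ∎

### 3.3 The Benjamin–Ono Hamiltonian of rank $r$

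Define
$$H_l=\tfrac12\sum_{m,n>0}\big(a^l_{-m}a^l_{-n}a^l_{m+n}+a^l_{-m-n}a^l_ma^l_n\big)+\sum_{m>0}(p_l+hm)\,a^l_{-m}a^l_m,$$
$$H=\sum_lH_l+\varepsilon\sum_{m>0}m\sum_{l>l'}a^l_{-m}a^{l'}_m .$$
Let $\mathcal C$ be (1.1) with $J_l$ in place of $\bar J_l$. Then
$$\mathcal C=2H-\varepsilon\sum_{m>0}m\,\alpha_{-m}\alpha_m+\tfrac13\pi_3-\tfrac g{12}\pi_1.\tag{3.3}$$
Let $\widehat H$ be $H|_V$ followed by projection to $V$ along $\sum_{m>0}\alpha_{-m}\mathcal F$. By (3.3), $I_2-2\widehat H$ is a scalar on each $V_N$.

**Lemma 3.3.** *Suppose $p/R\to p^0$ as $R\to\infty$, and let $c_i$ be the critical points of $\prod(\xi-p^0_l)$. The eigenvalues of $\widehat H/gR$ on $V_N$ tend to the numbers $\sum c_i|\nu^i|$, indexed by $(r-1)$-tuples of partitions $\nu^i$ of total size $N$.*

*Proof.* The limit operator is the second quantization of the compression of $\operatorname{diag}(p^0)$ to the sum-zero hyperplane. That compression has eigenvalues $c_i$. ∎

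## 4 Jack polynomials: a Calogero–Sutherland intertwiner

In this section we couple $\mathcal F$ to $n$ Calogero–Sutherland particles.

### 4.1 Standard formulas

Let $g>0$ be irrational, and let $\Lambda_n$ be the space of symmetric Laurent polynomials in $w_1,\dots,w_n$. Write $\mathsf p_m$ and $\mathsf e_m$ for multiplication by power sums and by elementary symmetric functions. Normalize the Jack polynomials $P_\nu$, $\nu_1\ge\dots\ge\nu_n$, by $P_\nu(1,\dots,1)=1$, and put $\xi_i=\nu_i+g(\frac{n+1}2-i)$. We use the following facts from [Ma, VI.6 and VI.10].

**(J1)** The $P_\nu$ are orthogonal on the torus for the Haar measure weighted by $\prod_{i<j}|w_i-w_j|^{2g}$. Up to a constant, $\frac12\sum\xi_i^2$ is their eigenvalue for
$$\mathsf H=\tfrac12\sum_iD_i^2+\tfrac g2\sum_{i<j}\frac{w_i+w_j}{w_i-w_j}(D_i-D_j),\qquad D_i=w_i\partial_{w_i}.$$

**(J2)** The Pieri rule is
$$\mathsf e_mP_\nu=\sum_{|I|=m}\ \prod_{i\in I,\,j\notin I}\frac{\xi_i-\xi_j+g}{\xi_i-\xi_j}\,P_{\nu+1_I}.$$

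**(J3)** Suppose $b_l=p_l+gn/2\in\mathbb Z$. Let $\mathsf G_l$ be the integral operator with kernel
$$\mathsf G_l(w,\tilde w)=\frac{\Gamma(g)^n}{n!}\prod_i(w_i/\tilde w_i)^{b_l}\prod_{i,j}(1-w_i/\tilde w_j)^{-g}.$$
By the Cauchy and norm formulas,
$$\mathsf G_lP_\nu=\prod_i\gamma(\xi_i-p_l)\,P_\nu,\qquad\gamma(\xi)=\frac{\Gamma(\xi+g/2)}{\Gamma(\xi+1-g/2)} .$$

### 4.2 The intertwining relations

Using Wick ordering, define
$$K_l={:}\exp\Big(\sum_{m\ne0}\frac{a^l_m}m\operatorname{ad}\mathsf p_m\Big){:}\ \mathsf G_l,\qquad\mathbb K=K_1K_2\cdots K_r .$$
Each matrix element of $\mathbb K$ in $\mathcal F$ is a finite combination of words in the $\mathsf p_m$ and $\mathsf G_l$.

**Proposition 4.1.** *$\mathbb K$ commutes with $\alpha_m+g\mathsf p_{-m}$ for $m\ne0$, and*
$$[H+g\mathsf H,\mathbb K]=g\varepsilon\sum_{m>0}m\,\big(\mathbb K\,\mathsf p_m\alpha_m-\alpha_{-m}\mathsf p_{-m}\,\mathbb K\big).\tag{4.1}$$

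*Proof.* By its definition, $K_l$ commutes with $a^l_m+g\mathsf p_{-m}$. This gives the first claim.

For (4.1), first take $r=1$ and drop the index $l$. Put $\Delta_m=\mathsf p_m(w)-\mathsf p_m(\tilde w)$ and $j(w)=\sum_{m\ne0}a_mw^m$. The kernel of $K$ is $\mathsf G\,{:}e^{\sum a_m\Delta_m/m}{:}$. Moving oscillators through it shows that $g^{-1}[H,K]$ is the Wick product of $K$ with
$$-\tfrac12\sum_i\big(j(w_i)^2-j(\tilde w_i)^2\big)-\sum_{m\neq0}a_m\big(\Theta_m+(p+h|m|)\Delta_m\big).$$
Here $\Theta_m=\operatorname{sgn}(m)\frac g2\sum\Delta_i\Delta_{m-i}$, summed over $i$ strictly between $0$ and $m$.

Since $\mathsf H$ is symmetric, the kernel of $[\mathsf H,K]$ is $(\mathsf H_w-\mathsf H_{\tilde w})K$. Use $[\mathsf H,\mathsf G]=0$ and
$$\frac{a+b}{a-b}(a^m-b^m)=a^m+b^m+2\sum_{0<i<m}a^ib^{m-i}\qquad(m>0).$$
This kernel is then the Wick product of $K$ with
$$\tfrac12\sum_i\big(j(w_i)^2-j(\tilde w_i)^2\big)+\sum_{m\ne0}a_m\Big(\Theta_m+p\Delta_m+hm\big(\mathsf p_m(w)+\mathsf p_m(\tilde w)\big)\Big).$$
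In the sum of the two expressions, the coefficient of $a_m$ is $\varepsilon m\,\mathsf p_m(\tilde w)$ for $m>0$ and $\varepsilon m\,\mathsf p_m(w)$ for $m<0$. This is (4.1).

For general $r$, put
$$H^{[l]}=H+g\mathsf H+g\varepsilon\sum_{m>0}m\Big(\sum_{l'>l}a^{l'}_{-m}\mathsf p_{-m}+\sum_{l'\le l}\mathsf p_ma^{l'}_m\Big).$$
In $H^{[l-1]}$ and $H^{[l]}$, the other currents couple to $J_l$ and $\Lambda_n$ only through the $a^l_m+g\mathsf p_{-m}$. So the case $r=1$ gives $H^{[l-1]}K_l=K_lH^{[l]}$. Hence $H^{[0]}\mathbb K=\mathbb KH^{[r]}$. ∎

After division by the eigenvalue of $\mathsf G=\mathsf G_1\cdots\mathsf G_r$, all matrix elements in the Jack basis are rational in $\xi$, $p$ and $g$. As an identity of difference operators in $\xi$, Proposition 4.1 therefore holds for all $p$ and $g$.

## 5 Vacuum eigenvalues: poles of a Coulomb gas

In this section we compute one residue of the trace of $\mathbb K$ in two ways. In position space it is a local operator. In the Jack basis its vacuum value is a period.

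**Proposition 5.1.** *Let $k\ge1$, and let $r>k+6$ be prime. There is a density $A_k(\bar J)$ of weight $k+1$, with derivative-free part $\rho_k$, such that $\oint A_k$ commutes with $I_2$ and has vacuum eigenvalue $\Pi_k(d)$.*

These requirements form a finite linear system over $\mathbb Q(g)$. It suffices to solve it for infinitely many values of $g$. We do so at
$$g_0=1+\frac k{rn},\qquad\gcd(k,n)=1 .$$

### 5.1 The residue is local

Let $0<g<\frac12$ be irrational and let all $b_l$ be integers. Put $\mathsf T=\operatorname{Tr}_{\Lambda_n}\mathbb K$. In the orthonormal Jack basis, the $\mathsf p_m$ are bounded band matrices, $\mathsf G_l=O(\prod(1+|\nu_i|)^{g-1})$, and $\mathsf H=O(1+|\nu|^2)$. Since $r(1-g)>3$, we may take traces in Proposition 4.1. Thus $\mathsf T$ preserves each $V_N$ and commutes with $\widehat H$, hence with $I_2$.

The trace is an integral over $rn$ angles $u^l_i$, with $l\in\mathbb Z/r$. In a local chart, up to the factor $\Gamma(g)^{rn}$ and a constant, its integrand is
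$$\prod_l\prod_{i<j}|u^l_i-u^l_j|^{2g}\prod_{i,j}\big(0-\mathrm i(u^l_i-u^{l+1}_j)\big)^{-g}\cdot\exp\Big(\mathrm i\sum_{l,i}\int_{u_i^{l+1}}^{u^l_i}J_l\,du\Big).\tag{5.1}$$
The exponential is ordered as in Section 1.1. Passing from Wick ordering to this ordering replaces each $2\sin(u/2)$ by $u$. Only differences of the $J_l$ occur in (5.1).

Consider a collision of $s\ge2$ points, $n_l$ of which have type $l$. The singular factor is homogeneous of degree $ge$, where
$$e=\tfrac12\sum_l(n_l-n_{l+1})^2-s\ \ge\ -s .$$
So the integral converges for $0<g<\frac12$. It equals the trace by Abel summation and dominated convergence.

By the usual resolution of the collision diagonals, $\mathsf T$ continues meromorphically in $g$. A cluster contributes simple poles at $ge+s-1+j=0$, where $j\geq0$ is the order in the Taylor expansion of the remaining factors. At $g_0$ this requires $e<0$ and $rn\mid e$. That happens only for the collision of all $rn$ points, and then $j=k+1$. Therefore
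$$\operatorname{Res}_{g=g_0}\mathsf T=\oint A(\bar J),$$
with $A$ homogeneous of weight $k+1$ and independent of $p$. This operator commutes with $I_2$ whenever the $p_l$ differ by integers, hence for all $p$.

### 5.2 The vacuum value is a period

By (J3), the vacuum value of $\mathsf T$ is $Z_n$, where
$$Z_m=\sum_{0\le j_1\le\dots\le j_m}\ \prod_{i=1}^m\prod_{l=1}^r\gamma\big(p_*-p_l+j_i+(i-\tfrac12)g\big),\qquad p_*=\max_l p_l .$$
This is unchanged by a common shift of the $p_l$, so we fix $p\in\mathbb Z^r$.

Put $\Gamma_d(\xi)=\prod_l\Gamma(\xi-p_l+1)$. The equation $d(\partial)\psi=Q\psi$ has the Frobenius solution
$$\psi=\sum_m\lambda^m\psi_m,\qquad\psi_m=\sum_{j\ge0}C_{j,m}\frac{z^\xi}{\Gamma_d(\xi)},\qquad\xi=p_*+j+mg,$$
where $C_{j,0}=1$ and, for $m\geq1$,
$$C_{-1,m}=0,\qquad C_{j,m}=C_{j-1,m}+\frac{\Gamma_d(\xi-1)}{\Gamma_d(\xi-g)}\,C_{j,m-1}.$$
Hence $C_{j,m}\to Z_m$ as $j\to\infty$.

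As $z\to+\infty$, the weights $z^\xi/\Gamma_d(\xi)$ form a Gaussian peak of growing width at $\xi\sim z^{1/r}$. Their sum is asymptotic to their integral, which does not depend on $m$. Thus $\psi_m/\psi_0\to Z_m$. Writing $\partial\log\psi=\sum\lambda^mS_m$, we obtain
$$\log\sum_{m\geq0}\lambda^mZ_m=\sum_{m\ge1}\lambda^m\int_{-\infty}^\infty S_m\,dt.\tag{5.2}$$

For $\operatorname{Re}g>0$, these integrals converge at $-\infty$. Each $S_m$ with $m\ge1$ solves the linearized Riccati equation, with a source built from the earlier $S_{m'}$. The homogeneous solutions are $\partial(\tilde\psi/\psi_0)$ with $d(\partial)\tilde\psi=z\tilde\psi$. They are exponentially small at $+\infty$, because $\psi_0$ is dominant.

By variation of constants, $S_m$ therefore has the asymptotic expansion given by (1.2), locally uniformly in $g$. With $\eta=\lambda z^{-\varepsilon}$, it reads
$$S_m\sim\sum_{j\ge-1}e^{-(j/r+m\varepsilon)t}\ [\eta^m]\ (1+\eta)^{-j/r}\sigma_j\Big(\frac1{1+\eta}\Big),\qquad\sigma_{-1}=1 .$$
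The integral of $S_m$ continues meromorphically in $g$, with poles only where $j/r+m\varepsilon=0$. For $g=g_0$ and $m\le n$, this forces $m=n$ and $j=k$. At $g_0$ we also have
$$[\eta^n](1+\eta)^{-k/r-i}=\binom{-k/r}n\langle\theta^i\rangle .$$
So (5.2) gives
$$\operatorname{Res}_{g=g_0}Z_n=-\frac1{rn}\binom{-k/r}n\,\Pi_k(d).$$

The constant is nonzero, so a multiple of $\oint A$ has vacuum eigenvalue $\Pi_k(d)$. The part of degree $k+1$ in $p$ of a vacuum eigenvalue is the derivative-free part of the density. Here it is $\rho_k$. This proves Proposition 5.1. ∎

## 6 Quantum Hamiltonians: interpolation in rank

In this section we extend $A_k$ from large prime $r$ to all $r$. We also show that its action on $\mathcal F$ is given by formulas uniform in $r$.

### 6.1 Two known theorems

**Theorem 6.1** (Feigin–Frenkel [FF1]). *The common kernel $\mathcal W$ of $\mathsf S_1,\dots,\mathsf S_{r-1}$ in the vertex algebra of the $J_l$ is freely generated by fields of weights $1,\dots,r$. Any $\oint A$ commuting with these screening operators has a density in $\mathcal W$.*

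The substitution $J_l\mapsto\bar J_l$ maps $\mathcal W$ onto its subalgebra $\bar{\mathcal W}=\mathcal W(\mathfrak{sl}_r)$.

**Theorem 6.2** (Schiffmann–Vasserot [SV], Maulik–Okounkov [MO]; see also [Ts]). *The operators $e_j=(\operatorname{ad}H)^j\alpha_{-1}$ and $f_j=(-\operatorname{ad}H)^j\alpha_1$ generate an action of the affine Yangian of $\mathfrak{gl}_1$ on $\mathcal F$. In particular:*

- *$[e_i,f_j]=\psi_{i+j}$, and $\psi_j$ acts on the vacuum $|0\rangle$ by a fixed polynomial in $r,\pi_1,\pi_2,\dots$;*
- *$\psi_ie_j$ is a combination of the $e_{j'}\psi_{i'}$ and $e_{j'}$, with coefficients depending only on $g$;*
- *for generic $(g,p)$, the $e_j$ generate $\mathcal F$ from $|0\rangle$.*

Let $\mathbb A=\mathbb C[r^{\pm1},\pi_1,\pi_2,\dots]$. For a word $y$ in $\alpha_{-1}$ and $H$, put $|y\rangle=y|0\rangle$. Call an operator $O$, defined for all $r$ and $p$, *universal* if each $O|y\rangle$ is a fixed $\mathbb A$-linear combination of vectors $|y'\rangle$.

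By Theorem 6.2, the $e_j$ and $f_j$ are universal. For $m\ge1$ we have $\alpha_{-m-1}\propto[e_1,\alpha_{-m}]$ and $\alpha_{m+1}\propto[f_1,\alpha_m]$, so all $\alpha_m$ are universal. By (3.3), so is $\mathcal C$.

### 6.2 Polynomial families

A *polynomial family* is a field defined for every $r$ by a finite sum of expressions
$$\sum_{l_1<\dots<l_s}c(l_1,\dots,l_s,r)\,M_1(J_{l_1})\cdots M_s(J_{l_s}),$$
where the $M_i$ are nonconstant differential monomials and $c\in\mathbb C[l_1,\dots,l_s,r^{\pm1}]$. Such families are closed under the vertex algebra operations and under $J_l\mapsto\bar J_l$. If a family vanishes, or is a total derivative, for infinitely many $r$, then the same holds for all $r$.

**Lemma 6.3.** *The Fourier modes of a polynomial family in $\mathcal W$ are universal.*

*Proof.* The algebra $\mathcal W$ contains $P_1=J$, a multiple $P_2$ of the Virasoro field, and a density $P_3$ of $3\mathcal C$. They can be chosen as polynomial families with symbols $\sum J_l^j$, such that $[\mathcal C,P_j]$ is a nonzero constant times $\mathsf DP_{j+1}$ for $j=1,2$. So their nonzero modes are universal. Their zero modes are $\pi_1$, $\pi_2+2gN-gr/12$ and $3\mathcal C$, which are also universal.

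For $j\ge3$ put $P_{j+1}=(3jg)^{-1}(P_3)_{(1)}P_j$. This field has symbol $\sum J_l^{j+1}$. Its modes are combinations of commutators of earlier modes, so they are universal. The same then holds for all normally ordered monomials in the $\mathsf D^iP_j$.

The monomials with $j\le r$ have independent symbols, so they form a basis of $\mathcal W$ by Theorem 6.1. Now take a family of weight $s$, and let $r\ge s$. The expansion of its symbol in this basis is determined by the terms involving only $J_1,\dots,J_s$. In the basis symbols, these terms do not depend on $r$. So the coefficients lie in $\mathbb C[r^{\pm1}]$. Subtract, and use induction on degree. ∎

The same argument shows that the polynomial families in $\bar{\mathcal W}$ have a $\mathbb C[r^{\pm1}]$-basis of monomials in the $\mathsf D^iP_j(\bar J)/r$, $j\ge2$. Their symbols are the differential monomials in the $\mathsf m_j$.

**Proposition 6.4.** *There is a polynomial family $A_k\in\bar{\mathcal W}$ of weight $k+1$, with derivative-free part $\rho_k$, such that $I_k=\oint A_k$ commutes with $I_2$ for every $r$. The operator $I_k$ is universal.*

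*Proof.* For large prime $r$, Proposition 5.1 gives a solution $A^{(r)}$. By Lemma 3.2 and Theorem 6.1, we may take it in $\bar{\mathcal W}$. Its symbol $\rho_k$ is $r$ times a fixed polynomial in the $\mathsf m_j$.

Suppose that a family $A\in\bar{\mathcal W}$ agrees with all the $A^{(r)}$, modulo total derivatives, in degrees above $e$, where $e\le k$. Modulo total derivatives, $\delta A$ is then a family of degree at most $e+1$. Its part of degree $e+1$ is $-\delta$ of the degree $e$ part of $A^{(r)}-A$.

In the variables $\mathsf m_j$, the derivation (3.1) does not depend on $r$. By Lemma 3.1, it is injective on local functionals of weight $k+1$ and degree $e$. So the degree $e$ part of $A^{(r)}-A$ has coefficients in $\mathbb C[r^{\pm1}]$, modulo total derivatives, and we can correct $A$ in degree $e$.

Descending induction gives a family $A_k$ such that $\delta A_k$ is a total derivative for infinitely many $r$, hence for all $r$. Lemma 6.3 gives universality. ∎

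*Proof of Proposition 1.1.* Existence is Proposition 6.4, and uniqueness is Lemma 3.1. By uniqueness, $I_k$ is invariant under cyclic permutations. So it commutes with $\mathsf S_r$ as well as with $\mathsf S_1,\dots,\mathsf S_{r-1}$. If $r\mid k$, then $\rho_k=0$. Otherwise, evaluation on $\xi^{r-1}(\xi-1)$ shows that $\rho_k\neq0$. ∎

## 7 Quantum stationary states: Bethe covectors

In this section we attach a joint eigencovector to each admissible solution and compute its eigenvalues.

### 7.1 Construction

Take $n=N$ in Section 4, and put $\mathsf W(v)=\langle0|\mathbb K|v\rangle$. Proposition 4.1 gives
$$\mathsf W(\alpha_{-m}v)=g[\mathsf p_m,\mathsf W(v)],\qquad\mathsf W(Hv)=g[\mathsf H,\mathsf W(v)]-g\varepsilon\sum_{m>0}m\,\mathsf W(\alpha_mv)\,\mathsf p_m .\tag{7.1}$$
For $v$ of level $N$, take the coefficient of $P_{\nu+(1,\dots,1)}$ in $\mathsf W(v)P_\nu$ and divide by the eigenvalue of $\mathsf G$ on $P_\nu$. The result $\chi_x(v)$ is a rational function of $x_i=\xi_i+\frac12$.

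For a word in the $\mathsf e_m$ and $\mathsf G_l$, (J2) and (J3) express this function as a sum over ways of distributing the indices $1,\dots,N$ among the factors $\mathsf e_m$. The weight of a term is the product of the following factors:

- $\omega(x_{ij})$ whenever $i$ stands in a factor to the left of the one containing $j$, where $\omega(x)=\dfrac{(x-g)(x-\varepsilon)}{x(x-1)}$;
- $\phi_l(x_j)$ whenever $j$ stands to the right of $\mathsf G_l$, where $\phi_l(x)=\dfrac{x-p_l-h}{x-p_l+h}$.

With $\phi=\prod\phi_l$, equations (1.4) read
$$\phi(x_i)=\prod_{j\ne i}\frac{\omega(x_{ij})}{\omega(x_{ji})}.\tag{7.2}$$

**Lemma 7.1.** *Let $x$ be an admissible solution. Then $\chi_x$ vanishes on $\sum_{m>0}\alpha_{-m}\mathcal F$, it is nonzero on $V_N$, and $\chi_x\widehat H=(g\sum x_j)\,\chi_x$.*

*Proof.* By (7.2), moving a factor $\mathsf e_m$ from one end of a word to the other does not change any weight. Hence commutators with $\mathsf p_m$ contribute zero. Also, $\operatorname{ad}\mathsf H$ multiplies our coefficient by $\sum x_j$. Now (7.1) gives the first and third claims.

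For the second claim, we show that
$$\chi_x\big((a^1_{-1})^N|0\rangle\big)=g^NN!\prod_j\frac\varepsilon{x_j-a}\prod_{i<j}\frac{x_{ij}^2-\varepsilon^2}{x_{ij}^2-1},\qquad a=p_1-h .$$
Write $\omega(x)=\frac{x^2-\varepsilon^2}{x^2-1}\,\omega_0(x)$, where $\omega_0(x)=1-\frac g{x(x+\varepsilon)}$. Induction on the power of $\operatorname{ad}\mathsf p_1$ reduces the formula to
$$\sum_i\Big[(x_i-a)\prod_{j\ne i}\omega_0(x_{ij})-(x_i-a-\varepsilon)\prod_{j\ne i}\omega_0(x_{ji})\Big]=\varepsilon N .$$
This is the residue theorem for $(\xi-a)\prod_j\omega_0(\xi-x_j)$. ∎

### 7.2 Eigenvalues

**Proposition 7.2.** *Let $(g,p)$ be generic and let $x$ be an admissible solution. Then $\chi_xI_k=\Pi_k(Y_x)\chi_x$ for all $k$. Distinct admissible solutions give linearly independent covectors.*

*Proof.* We first reduce the claim to an identity that can be tested in large rank.

By (7.1) and the universality of the $\alpha_m$, each $\mathsf W(|y\rangle)$ is a fixed $\mathbb A$-linear combination of operators $X\mathsf GX'$, where $X,X'$ are words in $\mathsf H$ and the $\mathsf p_m$. This follows by induction on the level and then on the length of $y$. So $\chi_x|y\rangle$ is a polynomial in the $\phi(x_j)$ with coefficients in $\mathbb A\otimes\mathbb C(x)$.

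Substituting (7.2), we get an element $U_y\in\mathbb A\otimes\mathbb C(x)$ that equals $\chi_x|y\rangle$ for every admissible solution in every rank. Since $I_k$ is universal, $\chi_xI_k|y\rangle$ is likewise given by an element $U_{k,y}$. The $|y\rangle$ span $\mathcal F$ generically, so it suffices to prove
$$U_{k,y}=\Pi_k(Y_x)\,U_y.\tag{7.3}$$

Both sides of (7.3) are rational in $r$ and involve finitely many $\pi_j$. Take $r$ to be a large prime, and consider the weights
$$p^*=(x_1-h,\ x_1+h,\ \dots,\ x_N-h,\ x_N+h,\ p_{2N+1},\dots,p_r).$$
On this family, the $x_j$ and the relevant $\pi_j$ are algebraically independent. It therefore suffices to prove (7.3) at a general point $(x,p^*)$.

At such a point, $Y_x$ is a polynomial. Its roots $p^\circ$ are obtained from $p^*$ by replacing $x_j\mp h$ with $x_j\mp\frac{1+g}2$. The operator $\mathsf S_1\mathsf S_3\cdots\mathsf S_{2N-1}$ is defined on the Fock space of weight $p^\circ$. It sends the vacuum to
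$$v^*=\prod_{j=1}^N\big(a_{-1}^{2j-1}-a_{-1}^{2j}\big)|0\rangle\in V_N,$$
of weight $p^*$. By Proposition 5.1, $I_kv^*=\Pi_k(Y_x)v^*$. The formula for $H$ gives $\widehat Hv^*=(g\sum x_j)v^*$.

We claim that this eigenvalue of $\widehat H$ is simple at a general point of the family. One example suffices. Apply Lemma 3.3 with limit polynomial $\xi^s\prod_j(\xi-M^j)^2$, where $s=r-2N\ge3$ and $M$ is large. Its critical points are $0$, the $M^j$, and points asymptotic to $\frac{s+2j-2}{s+2j}M^j$. These ratios lie in $(\frac12,1)$. Compare the scales $M^N,M^{N-1},\dots$ in turn. The equation $\sum c_i|\nu^i|=\sum M^j$ then forces one box at each $M^j$ and none elsewhere. This proves the claim.

Finally, keep $x$ fixed and perturb $d$ by a small multiple of a polynomial of degree less than $2N$. Choose the values of that polynomial at the $x_j\pm h$ so that $x$ becomes an admissible solution. By Lemma 7.1, $\chi_x$ belongs to the simple eigenvalue $g\sum x_j$ of $\widehat H$. So it is an eigencovector of $I_k$, and its eigenvalue tends to that of $v^*$ as the perturbation vanishes. Since $U_y$ and $U_{k,y}$ are continuous in $p$, (7.3) follows.

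Linear independence holds because the $\Pi_k(Y_x)$ determine $x$. ∎

## 8 Opers: Baker–Akhiezer functions and Bethe roots

In this section we pass from Bethe roots to opers and back. Both directions use a function $\Psi(\xi)=z^\xi\kappa(z,\xi)$, where $\kappa=1+O(z^{-1}\xi^{-1})$ is rational, satisfying
$$\mathcal L\Psi(\xi)=Y(\xi)\Psi(\xi-g)-\Psi(\xi+\varepsilon),\qquad\mathcal L=z^{-g}(L-z).\tag{8.1}$$

**Lemma 8.1.** *If (8.1) holds, then $Y$ determines $L$, the symbol of $L$ at $z=\infty$ is the polynomial part of $Y$, and $\Pi_k(L)=\Pi_k(Y)$.*

*Proof.* Write $L=\sum z^{-m}d_m(\partial)$ and $\kappa=\sum z^{-m}\kappa_m(\xi)$. Then (8.1) says
$$\sum_{i\le m}d_{m-i}(\xi-i)\kappa_i(\xi)=Y(\xi)\kappa_m(\xi-g)+\kappa_{m+1}(\xi)-\kappa_{m+1}(\xi+\varepsilon).$$
Inductively, the polynomial part determines $d_m$ and the remainder determines $\kappa_{m+1}$.

Equation (8.1) is also the operator identity
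$$(L-Q)\,\kappa(z,\partial)=\kappa(z,\partial-g)\,(Y(\partial)-Q).$$
So $\kappa(z,\partial)$ carries the WKB solution for $Y$ to the one for $L$. It multiplies that solution by a series $1+O(Q^{-1/r})$. This changes (1.2) by a $t$-derivative, which has no periods. ∎

### 8.1 From Bethe roots to opers

Let $x$ be an admissible solution, and put $Y=Y_x$. Define
$$y_j=x_j+h,\qquad\beta_j=\operatorname{Res}_{\xi=x_j-h}Y,\qquad \mathsf Z_{ij}=\frac{\beta_i}{x_{ij}-1},\qquad\kappa=1+\sum_j\frac{\big((z-\mathsf Z)^{-1}\beta\big)_j}{\xi-y_j}.$$
The matrix $\mathsf Z$ is invertible by Cauchy's determinant formula. By construction,
$$\operatorname{Res}_{\xi=y_j}\Psi=\beta_j\,\Psi(y_j-1),\qquad j=1,\dots,N.\tag{8.2}$$

**Proposition 8.2.** *Equation (8.1) holds for an oper $L=L_x$ of weight $p$ and level $N$. Its poles lie at eigenvalues of $\mathsf Z$.*

*Proof.* Let $\Phi$ be the right side of (8.1). The zeros of $Y$ at $y_j+g$ cancel the poles of $\Psi(\xi-g)$. The poles at $x_j-h$ cancel by (8.2). So $\Phi$ has poles only at the $y_j$.

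By (1.4), $\operatorname{Res}_{y_j}\Phi=-\beta_j\Psi(y_j-g)$. The zero of $Y$ at $y_j-1$ gives $\Phi(y_j-1)=-\Psi(y_j-g)$. Hence $\Phi$ also satisfies (8.2).

Choose $L$ so that $z^{-\xi}(L\Psi-z\Psi-z^g\Phi)$ vanishes at $\xi=\infty$. This triangular condition gives $L=\partial^r-\pi_1\partial^{r-1}+\cdots$, with coefficients that are differential polynomials in the entries of $(z-\mathsf Z)^{-1}\beta$. The difference has the form $\sum c_j/(\xi-y_j)$, and (8.2) gives $(z-\mathsf Z)c=0$. So $c=0$, which proves (8.1).

At $z=0$, conditions (8.2) give
$$\kappa(0,\xi)=\frac{\tau(\xi-h+1)}{\tau(\xi-h)}.\tag{8.3}$$
So the symbol of $L$ at $z=0$ is $Y(\xi)\kappa(0,\xi-g)/\kappa(0,\xi)=d(\xi)$. Since $Y=d\cdot(1-gN\xi^{-2}+\cdots)$, Lemma 8.1 shows that the level is $N$.

It remains to check the monodromy. Let $s=t-t_0$ at a pole. Let $\mathcal V\subset\mathbb C((s))$ be the closed span of the germs $\Psi(\xi)$, for $\xi$ outside a finite set. After clearing denominators, $\Psi$ is a nonzero differential operator applied to $e^{\xi t}$. Hence $s^M\mathbb C[[s]]\subset\mathcal V\subset s^{-M}\mathbb C[[s]]$ for large $M$. By (8.1), $\mathcal L$ preserves $\mathcal V$.

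For large $M$, the operator $\mathcal L-\lambda$ maps $s^M\mathbb C[[s]]$ bijectively onto $s^{M-e}\mathbb C[[s]]$. Here $e\ge r$, with equality exactly at a regular singularity. So $\mathcal L-\lambda$ has index $e$ on $\mathcal V$, and its kernel has dimension at least $e$. Thus $e=r$, and all solutions are convergent Laurent series. ∎

### 8.2 From opers to Bethe roots

**Proposition 8.3.** *Every oper of weight $p$ and level $N$ satisfies (8.1), with $Y$ given by (1.5) for a monic polynomial $\tau$ of degree $N$.*

*Proof.* For each pole $z_j$ fix $t_j=\log z_j$, and put $s=t-t_j$. The singularity is regular. Its exponents $\mu_1,\dots,\mu_r$ are distinct integers, independent of $\lambda$, with sum $\binom r2$.

Let $\psi_i=s^{\mu_i}+\cdots$ be the solution with no term $s^{\mu_{i'}}$ for $i'\ne i$. In the Frobenius recursion, $\lambda^m$ first appears at order $\mu_i+mr$, with nonzero coefficient. If this order were another exponent, a logarithm would occur for generic $\lambda$. So the $\mu_i$ are distinct modulo $r$, and the coefficient of $\lambda^m$ in $\psi_i$ has order exactly $\mu_i+mr$.

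Let $\mathcal V_j$ be the closed span of all these coefficients. It is $\mathcal L$-invariant, and its set of orders is $\Omega_j=\bigcup_i(\mu_i+r\mathbb N)$. For large $M$, the value of $\sum\mu_i$ shows that $\Omega_j$ omits exactly $M$ integers $n\ge-M$. So $\mathcal V_j$ is cut out of $s^{-M}\mathbb C[[s]]$ by $M$ functionals. Each is the coefficient of an omitted $s^n$ plus a combination of lower coefficients.

Let $R_m$ be the space of rational functions $f(z)=O(z^{m-1})$ whose only finite poles are at the $z_j$, of order at most $M$. The conditions
$$e^{\xi s}f\in\mathcal V_j\quad\text{for all }j\tag{8.4}$$
are polynomial in $\xi$. On $R_0$ they form a square system.

Use the basis $(z-z_j)^{-m}$ of $R_0$. Divide row $(j,n)$ by $\xi^n$ and column $(j,m)$ by $\xi^m$. As $\xi\to\infty$, the matrix becomes block diagonal with entries $z_j^{-m}/(n+m)!$. Each block is invertible, by Vandermonde's formula.

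The determinant is therefore a nonzero constant times a monic polynomial, which we write as $\tau_0(\xi)=\tau(\xi-h)$. A pole with exponents $-1,1,\dots,r-2,r$ contributes $1$ to its degree. The same scaling shows that the unique solution $\kappa\in1+R_0$ of (8.4) is $1+O(\xi^{-1})$.

By Cramer's rule, $\tau_0(\xi)\kappa(0,\xi)$ is proportional to the determinant of (8.4) on $zR_0$. That determinant is proportional to $\tau_0(\xi+1)$. Hence (8.3) holds.

Now $\mathcal L\Psi(\xi)=z^{\xi-g}f$, where $f=-z+O(1)$ lies in $R_2$ and satisfies (8.4) at $\xi-g$. So $\mathcal L\Psi(\xi)+\Psi(\xi+\varepsilon)$ is a multiple of $\Psi(\xi-g)$. This is (8.1). Setting $z=0$ and using (8.3) gives (1.5). Lemma 8.1 then gives $\deg\tau=N$. ∎

### 8.3 Smoothing of degenerate roots

The roots in Proposition 8.3 need not be admissible a priori. We deform them to admissible roots, at the cost of raising the rank. Let $\mathcal B$ be the set of pairs $(\tilde\tau,\tilde d)$ such that $\deg\tilde d\le r+2N$, $\tilde\tau$ is monic of degree $N$, and the roots of $\tilde\tau$ are an admissible solution for $\tilde d$. We do not require $\tilde d$ to be monic.

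**Proposition 8.4.** *The pair $(\tau,d)$ attached to any oper of level $N$ lies in the closure $\overline{\mathcal B}$.*

*Proof.* We realize the translates of $\tau$ as minors of one matrix, and then perturb the matrix.

Treat separately each coset of $\mathbb Z+g\mathbb Z$ that contains zeros of $\tau_0$. Put $\xi_{a,c}=\xi_0+s+a+cg$, with $s$ in a small disc. Choose $\xi_0$ and an integer $T$ so that, at $s=0$, all zeros in the coset have $a,c\ge1$ and $a+c\le T-2$. Define
$$F_i(s)=z^{-\xi_{0,0}}\,\mathcal L^{T-i}\Psi(\xi_{i-1,T-i})\in R_T,\qquad i=1,\dots,T .$$
Let $\ell_j$ be the coefficient of $z^{T-j}$ at infinity. With $b=T-a-c$, put
$$D_{a,c}=\det\big(\ell_j(F_i)\big)_{1\le j\le b,\ a<i\le T-c}.$$

*The unperturbed minors.* Let $\triangle=\{(a',c'):a'\ge a,\ c'>c,\ a'+c'<T\}$. By (8.1) and triangularity, omitting the factor $z^{-\xi_{0,0}}$,
$$F_{a+1}\wedge\dots\wedge F_{T-c}=\prod_{\triangle}Y(\xi_{a',c'})\cdot\bigwedge_{i=0}^{b-1}\mathcal L^c\Psi(\xi_{a+i,c}).\tag{8.5}$$
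Thus $D_{a,c}=(-1)^{bc+b(b-1)/2}\prod_\triangle Y$. For $a,c\geq1$ and $a+c\le T-2$ it follows that
$$\frac{D_{a+1,c}\,D_{a,c-1}\,D_{a-1,c+1}}{D_{a-1,c}\,D_{a,c+1}\,D_{a+1,c-1}}=\frac{Y(\xi_{a,c})}{Y(\xi_{a,c}-\varepsilon)}.\tag{8.6}$$

Consider $\tau_0(\xi)\bigwedge_{i<b}z^i\kappa(z,\xi+i)$. Up to a constant, its coordinates are the maximal minors of (8.4) on $R_b$. So it is polynomial in $\xi$, and it is nonzero when $\tau_0(\xi+b)\ne0$.

By (1.5), $\prod_\triangle(Y/d)$ telescopes to $\tau_0(\xi_{a,c})$ times a holomorphic unit in $s$. Also, $\mathcal L$ is injective on the functions in question, because of its leading term at infinity. Hence (8.5), divided by $\prod_\triangle d$, is holomorphic and nonzero at $s=0$. Likewise $D_{a,c}/\prod_\triangle d$ is $\tau_0(\xi_{a,c})$ times a unit.

*The perturbation.* Replace the $\ell_j$ by generic nearby functionals on $R_T$, and let $\tilde D_{a,c}$ be the new minors. The functions $\tilde D_{a,c}/\prod_\triangle d$ are holomorphic on the disc. They are close to the old ones, and they do not vanish at $s=0$.

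For $s\ne0$ the $F_i$ are independent, so varying the $\ell_j$ varies the matrix freely. Distinct minors are distinct irreducible polynomials in the entries. By Sard's theorem, the zeros of the $\tilde D_{a,c}/\prod_\triangle d$ are therefore simple, and no two of these functions share a zero.

Collect the corresponding points $\xi_{a,c}-h$ from all cosets. They are the roots of a polynomial $\tilde\tau$ close to $\tau$, and their differences avoid $0,\pm1,\pm g,\pm\varepsilon$. Let $\tilde Y$ be (1.5) for $\tilde\tau$ and $d$, and write $x=\xi_{a,c}-h$. The left side of (8.6) for the $\tilde D$ equals
$$\upsilon(x)\,\frac{\tilde Y(x+h)}{\tilde Y(x-h)},$$
where $\upsilon$ is holomorphic and uniformly close to $1$ near each root of $\tau$.

*The Bethe equations.* For any matrix, let $[A]$ be the minor on the columns $A$ and the top $|A|$ rows. For $i<j<k$ outside $A$ one has the Plücker relation (see [BFZ])
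$$[Aj][Aik]=[Ai][Ajk]+[Ak][Aij].$$
Put $m=T-c$. Apply the relation with $(j,k)=(m,m+1)$ twice: first with $i=a$ and $A=\{a+1,\dots,m-1\}$, then with $i=a+1$ and $A=\{a+2,\dots,m-1\}$. It follows that the left side of (8.6) equals $-1$ wherever $D_{a,c}=0$ and its six neighbours are nonzero. Hence
$$\upsilon(x)\,\frac{\tilde Y(x+h)}{\tilde Y(x-h)}=-1\qquad\text{at each root of }\tilde\tau .$$

It remains to absorb $\upsilon$ into $d$. Choose a function $\mu$, holomorphic and close to $1$ near the points $x_j\pm h$, such that $\mu(x+h)=\upsilon(x)\mu(x-h)$ near each root $x_j$ of $\tau$. This can be done successively along each progression of step $\varepsilon$.

Let $\tilde d-d$ be the remainder of $(\mu-1)d$ modulo $\tilde\tau(\xi-h)\tilde\tau(\xi+h)$. Then $(\tilde\tau,\tilde d)\in\mathcal B$. By Cauchy's formula for the remainder, $\tilde d\to d$ as the perturbation vanishes. ∎

## 9 Exact quantization conditions: completeness

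We now prove Theorem 1.5 in five steps. Steps 1 and 2 give Part I. Steps 3 to 5 give Part II.

### 9.1 Step 1: Solutions near the classical limit

For $1\le\ell\le N$, the equation $d(c+\ell/2)=d(c-\ell/2)$ has $r-1$ solutions. We call the pairs $(\ell,c)$ *types*. Choose $p$ so that:

- all these solutions are simple;
- $d(c+j/2)\ne0$ for integers $|j|\le N$;
- centres of distinct types do not differ by $j/2$ for any integer $|j|\le4N$.

Such $p$ form a nonempty open set. Indeed, take $d=R^rd_0(\xi/R)$ with $d_0$ generic and $R$ large. The centres are
$$Rc_i-\frac{\ell^2}{24R}\frac{d_0'''(c_i)}{d_0''(c_i)}+O(R^{-3}),$$
where the $c_i$ are the critical points of $d_0$. Since $r\ge3$, we may assume $d_0'''(c_i)\ne0$.

Choose multiplicities $n_{\ell,c}\geq0$ with $\sum\ell\,n_{\ell,c}=N$. There are $\dim V_N$ such choices. We seek a solution made of $n_{\ell,c}$ strings of each type, each of the form
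$$x_1=c-\tfrac{\ell-1}2+\sqrt g\,y,\qquad x_{i+1}=x_i+1+g\zeta_i\quad(1\le i<\ell).$$

Multiply equations (1.4) over the first $i$ roots of a string. For $i<\ell$, the limit at $g=0$ is
$$\frac{\zeta_i}{1+\zeta_i}=\frac{d(c-\ell/2)}{d(c-\ell/2+i)} .$$
The right side is not $0$, $1$ or $\infty$. So there is a unique nondegenerate solution, and $\zeta_i\ne0,-1$.

For $i=\ell$, both sides tend to $1$, and we compare the terms of order $\sqrt g$. Between different strings, a factor of (1.4) is
$$1+g\Big(\frac1{x_{ij}+1}-\frac2{x_{ij}}+\frac1{x_{ij}-1}\Big)+O(g).$$
Only strings of the same type contribute at order $\sqrt g$. Their parameters $y_a$ must satisfy
$$\varkappa\,y_a=\sum_{b\ne a}\frac2{y_a-y_b},\qquad\varkappa=\frac{d'}d\Big(c+\frac\ell2\Big)-\frac{d'}d\Big(c-\frac\ell2\Big)\ne0 .$$
These are Stieltjes' equations. They are solved by $\sqrt{2/\varkappa}$ times the zeros of a Hermite polynomial. Their Jacobian is $\varkappa$ times the sum of the identity and a graph Laplacian with positive weights, so it is invertible.

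The implicit function theorem in $\sqrt g$ now gives $\dim V_N$ distinct admissible solutions for small $g\neq0$. The number of admissible solutions is a constructible function defined over $\mathbb Q$. So it is at least $\dim V_N$ for all generic $(g,p)$.

### 9.2 Step 2: Proof of Part I

By Proposition 7.2, the covectors $\chi_x$ are linearly independent. With Step 1, there are exactly $\dim V_N$ of them. Let $(v_x)$ be the dual basis. Then $I_kv_x=\Pi_k(Y_x)v_x$, and these eigenvalues determine $x$.

### 9.3 Step 3: The fibre of $\overline{\mathcal B}$ over $d$ is finite

On $\mathcal B$, the residues of $Y$ at $x_j\pm h$ cancel. So $\oint Yd\xi=0$ on any circle whose distance from every $x_j$ exceeds $|h|$. This remains true on $\overline{\mathcal B}$.

Suppose the fibre over $d$ contains a sequence with $R=\max|x_j|\to\infty$. Pass to a subsequence along which all $x_j/R$ converge. Let $y\ne0$ be a limit, attained by $m\ge1$ of them. On a small circle around $y$, dilated by $R$,
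$$Y=d(\xi)\Big(1-g\sum_j(\xi-x_j)^{-2}+O(R^{-4})\Big).$$
Hence $\frac1{2\pi i}\oint Yd\xi\sim-gmr(Ry)^{r-1}\ne0$, a contradiction. The fibre is a bounded affine variety, so it is finite.

### 9.4 Step 4: The fibre has at most $\dim V_N$ points

For fixed roots with admissible differences, (1.4) imposes $N$ independent linear conditions on $\tilde d$. So $\overline{\mathcal B}$ is irreducible, of the same dimension as the space of polynomials $\tilde d$.

By Step 3 and the open mapping theorem for finite holomorphic maps, each neighbourhood of each point of the fibre maps onto a neighbourhood of $d$. The image of $\overline{\mathcal B}\setminus\mathcal B$ has smaller dimension. So if the fibre has $m$ points, every generic $\tilde d$ near $d$ has at least $m$ admissible solutions in a fixed bounded set.

Take $\tilde d$ generic and very close to $d(\xi)(1-\xi/R)^{2N}$, with $R$ large. Apply Lemma 7.1 and Proposition 7.2 in rank $r+2N$. They show that $\widehat H$ has at least $m$ eigenvalues at level $N$, counted with multiplicity, that stay bounded as $R\to\infty$.

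The polynomial $\xi^r(\xi-1)^{2N}$ has $r-1$ critical points at $0$, and its other critical points are positive. By Lemma 3.3, the number of eigenvalues of size $o(R)$ is the number of $(r-1)$-tuples of partitions of total size $N$. Hence $m\le\dim V_N$.

### 9.5 Step 5: Proof of Part II

By Part I, the fibre over $d$ contains $\dim V_N$ admissible solutions. By Step 4 it contains nothing else.

Let $L$ be any oper of weight $p$ and level $N$. By Propositions 8.3 and 8.4, it satisfies (8.1) with $Y=Y_x$ for an admissible solution $x$. By Lemma 8.1, $L=L_x$.

Conversely, each $L_x$ is an oper by Proposition 8.2, and $\Pi_k(L_x)=\Pi_k(Y_x)$ by Lemma 8.1. These periods determine $x$, so $x\mapsto L_x$ is a bijection. This completes the proof of Theorem 1.5. ∎
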